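\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title{Invariant measures for parabolic automorphisms\\ of hyperk\"ahler manifolds}
\author{Claude}
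\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-elementary group of automorphisms of a hyperk\"ahler manifold $M$ containing a parabolic element. Amerik and Verbitsky proved that the volume is $\Gamma$-ergodic. We show that every ergodic $\Gamma$-invariant probability measure, on $M$ or on any power of $M$, is a real analytic volume on a locally closed real analytic submanifold. The measure may live on a subvariety or on singular fibers, and the action may be imprimitive. After a canonical contraction there are only countably many ergodic measures, and every orbit closure is a manifold along the orbit. For actions not coming from a torus, we deduce that measurable conjugacies respecting a parabolic element are birational up to complex conjugation, and that non-trivial measurable factors have finite fibers.
\end{abstract}

\tableofcontents

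\section{Introduction}

\subsection{K3 surfaces}

A {\bf hyperk\"ahler manifold} here means a simply connected compact K\"ahler manifold $M$ with $H^{2,0}(M)$ spanned by a symplectic form. This form defines an $\Aut(M)$-invariant probability measure $\vol$. An automorphism $p$ is {\bf parabolic} if one of its powers acts on $H^2(M)$ as a non-trivial unipotent map. It then fixes a nef isotropic integral class $\ell\neq0$, unique up to a multiple. A group containing $p$ is {\bf non-elementary} if it does not fix $\ell$.

For K3 surfaces, Cantat \cite{C} proved that such a group is ergodic for $\vol$, and began the study of its other invariant measures. Cantat and Dujardin \cite[Theorem A]{CD1} classified them on all compact K\"ahler surfaces. An ergodic measure lives on a finite set or on an invariant curve, or it has a real analytic density on a totally real surface or on an open set. They point out that the main difficulty is to exclude immersed surfaces which accumulate on themselves. Orbit closures on surfaces are described, under additional hypotheses, in \cite{CD1,CD2}.

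\subsection{Hyperk\"ahler manifolds and their products}

In higher dimension, Amerik and Verbitsky \cite[Theorems A and B]{AV} proved that $p$ has dense orbits in almost all fibers of its Lagrangian fibration, and that a non-elementary group containing $p$ is ergodic for $\vol$. They asked whether the results of \cite{CD1} extend to hyperk\"ahler manifolds. Amerik and Cantat \cite{AC} later showed that the translation vector of $p$ has maximal generic rank. The fibration now exists unconditionally, by the proof of the SYZ conjecture \cite{EM,O}.

We describe all invariant measures, and we do it on products, so that joinings are included.

\begin{definition}
Let $X=M_1\times\dots\times M_k$ be a product of hyperk\"ahler manifolds. A group $\Gamma\subset\prod\Aut(M_j)$ is {\bf admissible} if it contains an element $p$ which is parabolic on every factor, and its image in every $\Aut(M_j)$ is non-elementary.
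\end{definition}

For $k=1$ this is the hypothesis of \cite[Theorem B]{AV}. The diagonal action of such a group on $M^k$ is also admissible.

\begin{definition}
A measure $\mu$ is {\bf analytic} if there is a locally closed real analytic submanifold, open in $\supp\mu$ and of full measure, on which $\mu$ has a positive real analytic density.
\end{definition}

In Subsection \ref{contr} we construct an equivariant birational morphism $c:X\to N$. On each factor it contracts the curves orthogonal to the whole orbit of $\ell$. If there are no such curves, then $N=X$.

\begin{thmA}
Let $\Gamma$ be admissible. Then every ergodic $\Gamma$-invariant probability measure on $X$ is analytic. The same holds on $N$, where these measures have even dimension and form a countable set.
\end{thmA}

\begin{thmB}
Let $\Gamma$ be admissible. For every $x\in N$, the closure $\overline{\Gamma x}$ is a real analytic submanifold of even dimension in a neighbourhood of $x$. There are only countably many orbit closures in $N$.
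\end{thmB}

In particular, the ergodicity theorem takes the following stronger form.

\begin{corollary}\label{unique}
There is a countable union $\Sigma\subset X$ of real analytic submanifolds of codimension at least $2$ such that every point outside $\Sigma$ has a dense orbit, and $\vol$ is the only invariant probability measure vanishing on $\Sigma$.
\end{corollary}

We say that $(M,\Gamma)$ is {\bf of Kummer type} if $M$ is birational to the quotient of an abelian variety by a finite group, in such a way that all elements of $\Gamma$ lift to affine maps. Applying the classification to joinings, we obtain an analogue of Ratner's rigidity theorems for horocycle flows \cite{R}.

\begin{thmC}
Let $\Gamma$ act on a hyperk\"ahler manifold $M$ through an admissible group which is not of Kummer type.
\begin{description}
\item[(i)] Suppose that $\Gamma$ also acts on a hyperk\"ahler manifold $M'$, and that the action on $M\times M'$ is admissible. Then any equivariant measurable map $\Phi:M\to M'$ with $\Phi_*\vol=\vol$ coincides almost everywhere with a generically finite rational map from $M$ to $M'$ or to its complex conjugate. This map is birational if $\Phi$ is a measurable isomorphism.
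\item[(ii)] Every non-trivial measurable factor of $(M,\vol,\Gamma)$ has finite fibers.
\end{description}
\end{thmC}

\subsection{Examples and outline of the proof}

Let $S$ be the Kummer surface of $E\times E$, with $E$ an elliptic curve. Let $\Gamma\subset SL(2,\Z)$ be generated by the two elementary matrices with off-diagonal entry $3$. Torsion points, the square of a circle subgroup of $E$, and $\vol$ give invariant measures of dimensions $0$, $2$ and $4$. Their products give measures of every even dimension from $0$ to $4n$ on $S^{[n]}$. So the codimension in Corollary \ref{unique} is optimal.

On the exceptional curve over the origin, $\Gamma$ acts as a Fuchsian group whose limit set is a Cantor set. Thus Theorem B, unlike Theorem A, is false before the contraction. Both parts of Theorem C also fail for $S$: all these actions are measurably conjugate as $E$ varies, and they have $(\R^2/\Z^2)/\pm1$ as a factor.

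We do not remove the assumption that $\Gamma$ contains a parabolic element. We also do not extend the finiteness theorem of \cite{CD1}, or its description of the boundary of the support.

The first step of the proof is Theorem \ref{subvar}: every invariant subvariety of $N$ carries two transversal abelian fibrations, whose translation vectors have discrete fibers. Its proof uses a bounded potential on the base. Potentials are also used in \cite{AC}, while \cite{G} studies the degeneracy of such maps by functional transcendence. We then move along the two fibrations in turn, as in \cite{C}, and take limits of closed subgroups of a torus, as in \cite{CD1}. Self-accumulation is excluded by showing that the density of the measure is algebraic. The passage from $N$ to $X$ uses results of Furstenberg and Zimmer, and the cross theorem for separately holomorphic functions.

\section{Basic notions}

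From now on $\Gamma$ is admissible, and ``analytic'' means real analytic unless we say otherwise. The group $\Gamma$ is countable. An ergodic measure is therefore analytic as soon as its restriction to one open set of positive measure is analytic.

\subsection{Lagrangian fibrations and the contraction}\label{contr}

Let $q$ be the Beauville-Bogomolov-Fujiki form of $M_j$, let $\ell_j$ be the class fixed by $p$, and let $V_j\subset H^{1,1}(M_j,\R)$ be the span of its $\Gamma$-orbit. This rational subspace contains a class of positive square. Hence it has Lorentzian signature, and $M_j$ is projective by \cite{H}.

\begin{theorem}[{\cite[Theorem 1.2]{EM}, \cite{O}; Lo Bianco, see \cite[Theorem B]{AC}}]
A multiple of $\ell_j$ is the pullback of an ample class under a Lagrangian fibration $\varpi_j:M_j\to B_j$. A power of $p$ preserves every fiber of $\varpi_j$.
\end{theorem}

Write $\pi:X\to B$ for the product of these fibrations. Replacing $p$ by a power, we assume that $\pi p=\pi$ and that $p^*$ is unipotent. Then
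\begin{equation}\label{unip}
(p^*-1)^2a=\lambda_j\,q(a,\ell_j)\,\ell_j\quad\text{for }a\in V_j,\quad\text{with }\lambda_j>0.
\end{equation}

\begin{lemma}\label{zar}
The Zariski closure in $O(V_j)$ of any finite index subgroup of $\Gamma$ contains the identity component $SO^+(V_j)$.
\end{lemma}

\begin{proof}
A non-zero vector of $V_j$ is not orthogonal to the whole orbit of $\ell_j$, and non-proportional isotropic vectors are not orthogonal. Applying \eqref{unip} to powers of conjugates of $p$, we see that all finite index subgroups act irreducibly on $V_j$. A connected Lie subgroup of $SO(1,m)$ acting irreducibly is $SO^+(1,m)$, by \cite{DO}.
\end{proof}

Choose a basis of $V_j$ in the orbit of $\ell_j$, and let $h_j$ be the sum of its elements. This class is big and semiample. It defines a birational morphism $M_j\to N_j$ onto a normal projective variety, contracting exactly the curves orthogonal to $V_j$. Consequently $\Gamma$ acts on $N_j$, all the maps $\varpi_j\gamma$ factor through $N_j$, and all classes of $V_j$ come from $N_j$. Let $c:X\to N$ be the product of these morphisms.

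Let $H$ be an ample bundle on $N$ whose class is a sufficiently divisible multiple of $\sum h_j$. Since $\Pic N$ injects into $H^2(X,\Z)$, formula \eqref{unip} gives
\begin{equation}\label{LH}
p^*L\otimes L^{-1}=\pi^*H_B,\qquad\text{where }L:=p^*H\otimes H^{-1},
\end{equation}
with $H_B$ very ample. The same applies to any positive power of $p$. For a curve $C$ in a fiber of $\pi$ and all $m\in\Z$, we have $0\le (p^m)^*H\cdot C=H\cdot C+mL\cdot C$. Thus $L$ is numerically trivial on the fibers of $\pi$.

The projection of an ample class of $M_j$ to $V_j^\perp$ is relatively ample over $N_j$. Its orbit is finite, since $q$ is negative definite on $V_j^\perp\subset H^{1,1}(M_j,\R)$. Summing over these orbits and taking a multiple, we obtain a $\Gamma$-invariant $c$-very ample line bundle $H'$ on $X$.

\subsection{Subgroups of tori and ergodic measures}

A compact real torus $\T$ has countably many closed subgroups. The first lemma is the argument of \cite[Proposition 6.1]{AV}.

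\begin{lemma}\label{generic}
Let $S$ be a connected analytic manifold, $t:S\to\T$ an analytic map, and $G$ the closed subgroup generated by $t(S)$. Then $\overline{\langle t(s)\rangle}=G$ for almost all $s$. If $t$ has discrete fibers, then $\dim G\ge\dim S$.
\end{lemma}

\begin{proof}
A character which is non-trivial on $G$ kills $t(s)$ only for $s$ in a proper analytic subset. A map with discrete fibers is an immersion somewhere.
\end{proof}

\begin{lemma}\label{jump}
Let $a_m\to a$ in $\T$, with $a_m\notin G:=\overline{\langle a\rangle}$. If the groups $\overline{\langle a_m\rangle}$ converge to $G'$ in the Hausdorff topology, then $\dim G'>\dim G$.
\end{lemma}

\begin{proof}
Clearly $G'$ is a closed subgroup containing $G$. As $\T/G'$ has no small subgroups, $a_m\in G'$ for large $m$. Hence $G$ is not open in $G'$.
\end{proof}

\begin{lemma}\label{carrier}
Let a group act by automorphisms on a real or complex algebraic variety, preserving an ergodic probability measure $\mu$. Let $e$ be the least dimension of a subvariety of positive measure. Then $\mu$ is carried by an invariant subvariety of dimension $e$.
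\end{lemma}

\begin{proof}
Take an irreducible subvariety of dimension $e$ and positive measure. Its distinct translates have equal measures and meet in null sets, so there are finitely many. Their union has full measure.
\end{proof}

\section{Invariant subvarieties}

In a smooth family of complex tori, the translation group of a fiber $F$ is $H_1(F,\R)/H_1(F,\Z)$. The Gauss-Manin connection identifies it locally with a fixed real torus. A holomorphic fiberwise translation is thus given locally by an analytic map from the base to this torus, called its {\bf translation vector}.

\begin{theorem}\label{subvar}
Let $Y\subset N$ be an irreducible subvariety whose stabilizer $\Gamma_Y$ has finite index. Let $\widetilde Y\to Y$ be an equivariant projective resolution, $\pi_1:\widetilde Y\to B_Y$ the Stein factorization of $\pi$, and $g=\dim B_Y$. There are a power $p_1\in\Gamma_Y$ of $p$, an element $\gamma\in\Gamma_Y$ and a smooth dense Zariski open set $B^0\subset B_Y$ with the following properties.
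\begin{description}
\item[(i)] Over $B^0$, the map $\pi_1$ is smooth, its fibers are abelian varieties of dimension $g$, and $p_1$ acts on them by translations. In particular, $\dim Y=2g$.
\item[(ii)] The translation vector of $p_1$ has discrete fibers.
\item[(iii)] The map $(\pi_1,\pi_1\gamma):\widetilde Y\to B_Y\times B_Y$ is generically finite.
\end{description}
\end{theorem}

\begin{proof}
Replace $p$ by a power which preserves $Y$ and acts trivially on $B_Y$.

{\bf Step 1: the second fibration.} Let $F$ be a general fiber of $\pi_1$, and $F_j$ its image in $N_j$. The homogeneous polynomial $P_j(a)=a^{\dim F_j}\cdot F_j$ on $V_j$ is non-zero at $h_j$. It is invariant under adding multiples of $\ell_j$, since $\varpi_j$ contracts $F_j$. Any $a$ with $q(a,\ell_j)\ne0$ becomes isotropic after adding such a multiple. Hence $P_j$ does not vanish identically on the isotropic cone.

Take a finite index subgroup of $\Gamma_Y$ with irreducible Zariski closure in $\prod O(V_j)$. By Lemma \ref{zar}, none of the functions $\gamma\mapsto P_j(\gamma^*\ell_j)$ vanishes identically on it. So they are all non-zero at some $\gamma$. Then $\varpi_j\gamma$ is generically finite on $F_j$ for each $j$, and $\pi\gamma$ is generically finite on $F$. This proves (iii) and the inequality $\dim F\le g$. If $g=0$ we are done, so assume $g>0$.

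{\bf Step 2: a maximum principle.} Replacing $H$ by a multiple, we may assume that $L$ restricts to an element of $\Pic^0$ on general fibers. Choose a non-zero section $s$ of some $H_B^r$ on $B_Y$ such that $B^0=\{s\ne0\}$ is smooth and $\pi_1$ is smooth over it. Put
\[
\beta(b)=L|_{F_b}\in\Pic^0(F_b)=H^1(F_b,\R)/H^1(F_b,\Z),\qquad F_b=\pi_1^{-1}(b).
\]
Locally, $\beta$ is an analytic map to a fixed torus. Its level sets are complex analytic, because flat sections of the family $\Pic^0(F_b)$ are holomorphic. We claim that they are discrete.

Let $\mathcal D\subset B^0$ be the set of points which are not isolated in their level set. It is closed. Indeed, if $b\notin\mathcal D$, its level set misses a small sphere around $b$. Nearby level sets also miss this sphere. They meet the ball in compact complex analytic sets, which are finite.

Let $\kappa$ be the Fubini-Study curvature form of $H_B$, and $\theta$ the curvature of a smooth metric on $L$ over $\widetilde Y$. By \eqref{LH}, there is a smooth function $\phi$ on $\widetilde Y$ with
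\[
p^*\theta-\theta+dd^c\phi=\pi_1^*\kappa .
\]
On $F_b$ we can write $\theta=dd^c\psi$. Then $\psi\circ p-\psi+\phi$ is pluriharmonic on $F_b$, hence equal to a constant $u(b)$. This constant is the integral of $\phi$ against any $p$-invariant probability measure on $F_b$. Thus $u$ is bounded on $B^0$. Taking weak limits of such measures shows that it is continuous.

Let $\iota:\Delta\to B^0$ be a non-constant holomorphic disc in a level set of $\beta$. On the family pulled back to $\Delta$, the bundle $L$ differs from a unitary flat bundle by a fiberwise trivial bundle. The latter comes from $\Delta$ and is trivial. So we can write $\theta=dd^c\psi$ on the whole pulled back family, which gives $dd^c(u\circ\iota)=\iota^*\kappa$. Hence the function
\[
w=u+\tfrac1{2r}\log\|s\|^2
\]
satisfies $dd^c(w\circ\iota)=\frac12\iota^*\kappa$. It is subharmonic and non-constant on the disc.

Now $w$ tends to $-\infty$ at the boundary of $B^0$. If $\mathcal D\neq\emptyset$, then $w|_{\mathcal D}$ attains its maximum. There is a disc as above through a point of maximum, and it lies in $\mathcal D$. This contradicts the maximum principle and proves the claim.

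{\bf Step 3: the fibers.} By Lemma \ref{generic}, there is $b\in B^0$ such that $\beta(b)$ generates a closed subgroup of real dimension at least $2g$. On $F=F_b$, the class of $H$ is nef, big and $p$-invariant. If $\alpha$ is an ample class on $F$, then $mH-\alpha$ is effective for some $m$. So the ample classes $(p^l)^*\alpha$ have bounded degree and are finite in number. By the Fujiki-Lieberman theorem, some power $p^l$ belongs to the connected algebraic group $G=\Aut^0(F)$.

Consider the homomorphism $\chi:G\to\Pic^0(F)$, $a\mapsto a^*H\otimes H^{-1}$. Its image is an abelian variety containing $l\beta(b)$, so it has dimension at least $g$. The stabilizer $G_y$ of any point $y\in F$ is affine, since it acts faithfully on a jet space. Hence $G_y^0\subset\ker\chi$, and
\[
g\ge\dim F\ge\dim G/G_y\ge\dim G/\ker\chi\ge g.
\]
So all orbits are open, and $(\ker\chi)^0=G_y^0$ for every $y$. This group acts trivially, so $\ker\chi$ is finite. Therefore $G$ is an abelian variety of dimension $g$ acting simply transitively on $F$.

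Every fiber over $B^0$ is now a projective manifold diffeomorphic to a torus, hence an abelian variety. The map $p_1=p^l$ acts trivially on its first cohomology, so it is a translation. The isogeny defined by the polarization $H$ is constant in flat coordinates, and it maps the translation vector to $l\beta$. Thus (ii) follows from Step 2.
\end{proof}

Put $\pi_2=\pi_1\gamma$ and $p_2=\gamma^{-1}p_1\gamma$. Let $Y^\circ\subset\widetilde Y$ be the dense Zariski open set where both $\pi_i$ take values in $B^0$, the map $(\pi_1,\pi_2)$ is \'etale, and $\widetilde Y\to Y$ is an isomorphism.

\begin{corollary}\label{erg}
(i) The group $\langle p_1,p_2\rangle$, and every finite index subgroup of $\Gamma_Y$, is ergodic for the Lebesgue class on $Y$.

(ii) There are only countably many subvarieties $Y$ as in Theorem \ref{subvar}.
\end{corollary}

\begin{proof}
(i) By Lemma \ref{generic}, all non-trivial powers of $p_i$ are ergodic on almost every fiber of $\pi_i$. An invariant function is therefore almost everywhere a function of $\pi_1$, and also a function of $\pi_2$. Up to null sets it is locally constant on the connected manifold $Y^\circ$.

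(ii) The cycle $\Gamma Y$ is a $\Gamma$-fixed point of the Chow variety of $N$. The latter has countably many projective components, and the fixed locus is Zariski closed. A curve in the fixed locus would sweep out an invariant subvariety of odd dimension $\dim Y+1$. This contradicts Theorem \ref{subvar}.
\end{proof}

\section{Orbit closures}

\subsection{Boxes}

We keep the notation above. For $i=1,2$, let $\T_i$ be the translation group of the fibers of $\pi_i$, and $\ft_i=\ker d\pi_i$ its Lie algebra. Let $t_i$ be the translation vector of $p_i$, viewed as a local function on $B^0$ or on $Y^\circ$. Put $G_i(y)=\overline{\langle t_i(y)\rangle}$, and let $T_i(y)$ be its identity component. These groups depend only on $\pi_i(y)$. The closure of the $p_i$-orbit of $y$ is $G_i(y)y$.

On $Y^\circ$, the map $\pi_2$ is a local embedding of each fiber of $\pi_1$. So Lemma \ref{generic} gives, for $y\in Y^\circ$ and any subtorus $T\subset\T_1$,
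\begin{equation}\label{twist}
z\in Y^\circ\ \text{ and }\ \dim G_2(z)\ge\dim T\quad\text{for almost all }z\in Ty.
\end{equation}
Here and below, the indices $1$ and $2$ can be exchanged.

A {\bf chart} is an open set $O\subset Y^\circ$ identified by $(\pi_1,\pi_2)$ with a product $O_1\times O_2$ of contractible open sets. If $G\subset\T_i$ is a closed subgroup of dimension $d$, the analytic set $t_i^{-1}(G)\subset O_i$ has dimension at most $d$, because $t_i$ has discrete fibers. Outside a subset of dimension less than $d$, it is a $d$-dimensional manifold. We call $y$ {\bf $i$-regular} if $t_i^{-1}(G_i(y))$ is a manifold of dimension $\dim G_i(y)$ near $\pi_i(y)$.

\begin{definition}
A {\bf box of rank $d$} is a subset $S_1\times S_2$ of a chart with the following properties. Each $S_i$ is a connected $d$-dimensional submanifold of the form $t_i^{-1}(G_i)\cap O_i$, with $G_i\subset\T_i$ a closed subgroup of dimension $d$. Every slice $\{b_1\}\times S_2$ is open in a $G_1^0$-orbit, and every slice $S_1\times\{b_2\}$ is open in a $G_2^0$-orbit.
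\end{definition}

A set $Q\subset Y^\circ$ is {\bf saturated} if, for all $y\in Q$ and $i=1,2$, it contains almost every point of $T_i(y)y$.

\begin{lemma}\label{box}
Let $Q$ be a saturated set on which $\dim G_1=\dim G_2=d$, and let $y\in Q$.
\begin{description}
\item[(i)] Let $\Delta\ni y$ be a connected open piece of $T_1(y)y$ in a chart. Then $t_2(\Delta)\subset t_2(y)+T_2(y)$. Almost every $z\in\Delta$ is $2$-regular and has $T_2(z)=T_2(y)$.
\item[(ii)] If $y$ is $1$-regular and $2$-regular, then it lies in a box of rank $d$, with groups $G_i(y)$, contained in $\overline Q$.
\end{description}
\end{lemma}

\begin{proof}
(i) Let $G$ be the closed group generated by $t_2(\Delta)$. It equals $G_2(z)$ for almost all $z\in\Delta$, so it has dimension $d$. It contains $G_2(y)$, so $G^0=T_2(y)$. The inclusion follows because $\Delta$ is connected. The $d$-dimensional manifold $\pi_2(\Delta)$ lies in $t_2^{-1}(G)$ and meets its non-regular part in a null set.

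(ii) Choose a chart around $y$ in which the sets $S_i=t_i^{-1}(G_i(y))$ are connected $d$-dimensional manifolds. Put $P=Q\cap(S_1\times S_2)$. For $z\in P$ we have $T_i(z)=T_i(y)$. By (i), the germ of $T_1(y)z$ at $z$ lies in the slice $\{\pi_1(z)\}\times S_2$, and it is open there. By analytic continuation the whole slice is tangent to $T_1(y)$-orbits. So the slice lies in $T_1(y)z$, and almost all its points belong to $P$. The same holds for the other slice through $z$.

Starting from $y$, we find that almost every slice of either kind meets $P$. Thus $P$ is dense in $S_1\times S_2$, and the tangency holds on all slices by continuity.
\end{proof}

\subsection{Closed invariant sets}

\begin{proposition}\label{closed}
Let $F\subset\widetilde Y$ be a closed set, invariant under $p_1$ and $p_2$, which meets $Y^\circ$. Then some box is an open subset of $F$.
\end{proposition}

\begin{proof}
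Let $d$ be the largest dimension of a subtorus $T$ of $\T_1$ or $\T_2$ such that $Ty\subset F$ for some $y\in Y^\circ$. Then $\dim G_i\le d$ on $F\cap Y^\circ$. Let $Q\subset F\cap Y^\circ$ be the set where both dimensions equal $d$. By \eqref{twist}, it is saturated. Applying \eqref{twist} twice, starting from $Ty$, shows that it is non-empty.

By Lemma \ref{box} (i), moving along $T_1$ and then along $T_2$ gives a point $y\in Q$ which is $1$-regular and $2$-regular. It lies in a box contained in $F$.

Suppose that points $y_m\in F$ outside this box converge to $y$. After passing to a subsequence, we may assume that $t_1(y_m)\notin G_1(y)$, say, and that $G_1(y_m)$ converges to a group $G'$. Then $G'y\subset F$, and $\dim G'>d$ by Lemma \ref{jump}. This contradicts the choice of $d$. So $F$ coincides with the box near $y$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The group $\Gamma$ permutes transitively the components of the Zariski closure of $\Gamma x$. The point $x$ avoids all proper invariant subvarieties of this closure. So it lies on a single component $Y$, and $\widetilde Y\to Y$ is an isomorphism along its orbit.

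Apply Proposition \ref{closed} to the closure $F$ of $\Gamma_Yx$ in $\widetilde Y$. The orbit meets the box, so $F$ is an analytic manifold of dimension $2d$ near $x$.

The set $\overline{\Gamma x}$ is determined by $Y$ and by any non-empty open piece of the box. Such a piece can be specified by two closed subgroups of tori and an element of a countable base of the topology. By Corollary \ref{erg} (ii), there are countably many possibilities.
\end{proof}

\section{Invariant measures}

\subsection{Measures on the contracted variety}

\begin{proposition}\label{meas}
Let $\mu$ be a $\Gamma_Y$-invariant ergodic probability measure on $\widetilde Y$ with $\mu(Y^\circ)=1$. Then almost every point has a neighbourhood in which $\mu$ is a positive analytic density on a box.
\end{proposition}

\begin{proof}
{\bf Step 1: the density on a box.} The conditional measures of $\mu$ on the fibers of $\pi_i$ are $p_i$-invariant, hence $T_i$-invariant. So $\mu$ is the average of the Haar measures on the tori $T_i(y)y$. By \eqref{twist}, $\dim G_1=\dim G_2$ almost everywhere. Moreover, every Borel set of full measure contains a saturated one of full measure. To obtain it, remove the points at which saturation fails, and repeat countably many times.

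Let $d$ be a value of $\dim G_i$ taken with positive probability. Choose a saturated set $Q$ of full measure in $\{\dim G_1=\dim G_2=d\}$. By Lemma \ref{box}, it is covered up to a null set by countably many boxes of rank $d$. Let $Z=S_1\times S_2$ be one of them with $\mu(P)>0$, where $P=Q\cap Z$.

The conditional measures of $\mu|_P$ on the slices of either kind are multiples of Haar measure on the whole slice. So both marginals of $\mu|_P$ are equivalent to Lebesgue measure, and $\mu|_P$ has a density
\[
\rho_1(b_1)\,v_1(b_1,b_2)=\rho_2(b_2)\,v_2(b_1,b_2).
\]
Here the $\rho_i$ are measurable, and the $v_i$ are the positive analytic densities of the Haar measures. Fixing a typical $b_2$, we see that $\rho_1$ is analytic and positive.

By ergodicity $\mu$ is carried by $\Gamma_YP$. It is therefore absolutely continuous with respect to the Hausdorff measure $\mathcal H^{2d}$, and carried by countably many manifolds of dimension $2d$. This shows that $d$ is unique and that $\mu(Z\setminus P)=0$. It remains to show that the translates of $Z$ do not accumulate at a typical point.

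{\bf Step 2: the density is algebraic.} At almost every $y$, let $\pm\xi(y)\in\Lambda^{2d}_\R T_y\widetilde Y$ be the multivector tangent to a translate of $Z$ through $y$ on which the density of $\mu$ equals $1$. It is well defined almost everywhere and equivariant. On $\Gamma_YZ$ we have $\mu=|\xi|^{-1}\mathcal H^{2d}$.

The differentials of $\pi_2$ and $\pi_1$ induce isomorphisms
\[
I_1(b_1,b_2):\Lambda^d_\R\ft_1(b_1)\to\Lambda^d_\R T_{b_2}B^0,\qquad
I_2(b_1,b_2):\Lambda^d_\R\ft_2(b_2)\to\Lambda^d_\R T_{b_1}B^0 .
\]
The Lie algebras $\ft_i(b)$ form algebraic vector bundles, so the $I_i$ are semi-algebraic in a small semi-algebraic chart. Fix $(a_1,a_2)\in Z$. Translation invariance along the two kinds of slices gives, on $Z$,
\[
\xi(b_1,b_2)=\pm\Big(I_2(b_1,a_2)I_2(a_1,a_2)^{-1}\otimes I_1(b_1,b_2)I_1(b_1,a_2)^{-1}\Big)\xi(a_1,a_2).
\]
Thus $\xi|_Z$ extends to a semi-algebraic section over the chart.

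Regard $\widetilde Y$ as a real algebraic variety, and let $e$ be as in Lemma \ref{carrier}. The image of $\mu$ under $\xi\otimes\xi$ is an ergodic measure on the total space of a real algebraic vector bundle. It charges a semi-algebraic set of dimension $e$. By Lemma \ref{carrier}, it is carried by an algebraic set $R$ of dimension at most $e$. In a fiberwise compactification of the bundle, the limit points of $R$ at infinity form a semi-algebraic set of dimension less than $e$. Its projection to $\widetilde Y$ is $\mu$-null. Hence $|\xi|$ is essentially bounded near almost every point.

{\bf Step 3: the dimension of the support.} Let $y\in Y^\circ\cap\Gamma_YZ$ be such a point, with orbit dense in $\supp\mu$. Almost every point has these properties. Shrink $Q$ to a saturated subset of $\Gamma_YZ$ of full measure on which $|\xi|$ is bounded near $y$.

For $z\in Q$ near $y$, the map $(u_1,u_2)\mapsto\exp(u_2)\exp(u_1)z$ is bi-Lipschitz near $0\in\ft_1\oplus\ft_2$, uniformly in $z$. By saturation and Lemma \ref{box} (i), it sends almost all small elements of $\Lie T_1(z)\oplus\Lie T_2(z)$ into $Q$. So the ball of small radius $r$ around $z$ has $\mu$-measure at least $\epsilon r^{2d}$, with $\epsilon>0$ independent of $z$ and $r$.

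These points $z$ are dense in $\supp\mu$ near $y$. Hence $\supp\mu$ has Minkowski dimension at most $2d$ there. By Theorem B it is a manifold near $y$, and it contains a translate of $Z$ through $y$. The two coincide near $y$.
\end{proof}

\begin{proof}[Proof of Theorem A on $N$]
Let $\mu$ be ergodic on $N$. By Lemma \ref{carrier}, it is carried by the finitely many translates of an irreducible variety $Y$, and it vanishes on proper subvarieties of $Y$. Proposition \ref{meas} applies to its normalized restriction to $Y$. So $\mu$ is analytic, of even dimension.

Two analytic measures with the same support are equivalent on a non-empty open part of it. If they are ergodic, they are equal. The support of an ergodic measure is an orbit closure, so countability follows from Theorem B.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
By Corollary \ref{erg} (i), an orbit closure other than $N$ has empty interior. By Theorem B, the points of $N$ with non-dense orbit therefore lie on countably many manifolds of codimension at least $2$. Let $\Sigma$ be the union of their preimages and of the exceptional locus of $c$. An ergodic measure vanishing on $\Sigma$ has full support, so it equals $\vol$. The ergodic decomposition finishes the proof.
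\end{proof}

\subsection{Separately analytic functions}

Call a measurable function on $S_1\times S_2$ {\bf separately analytic} if, on almost every slice of either kind, it agrees almost everywhere with an analytic function. When the $S_i$ are connected, such a function vanishes almost everywhere as soon as it vanishes on a set of positive measure.

We use the cross theorem of Siciak, Zahariuta and Nguyen-Zeriahi; see \cite{JP}. Let $U\subset\C^d$ be a convex domain, and let $E_1,E_2\subset U$ be locally pluriregular. The theorem says that a separately holomorphic function on $(E_1\times U)\cup(U\times E_2)$ extends holomorphically to a neighbourhood of this set. Recall also that a non-pluripolar set becomes locally pluriregular after removing a pluripolar subset, and that pluripolar sets meet $\R^d$ in null sets.

\begin{lemma}\label{cross}
Near almost every point, a separately analytic function $f$ agrees almost everywhere with an analytic function.
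\end{lemma}

\begin{proof}
We may work on $I\times I$, with $I\subset\R^d$ a closed cube. Let $U\subset\C^d$ be the $\epsilon$-neighbourhood of $I$. Let $E_1$ be the set of $x$ for which the analytic version of $f(x,\cdot)$ extends holomorphically to $U$ with bound $1/\epsilon$. Define $E_2$ symmetrically. As $\epsilon\to0$, these sets exhaust almost all of $I$.

By Lusin's theorem, after an arbitrarily small loss of measure, the extensions depend continuously on the point of $E_i$. Removing null sets, we make each $E_i$ locally pluriregular, with every point a density point. The two extensions are continuous on $E_1\times E_2$ and agree almost everywhere, so they agree there. For $x\in E_1$, the cross theorem gives a ball $W\ni x$ and an analytic function on $W\times I$ which equals $f$ almost everywhere on $(E_1\cap W)\times I$. By the remark above, it equals $f$ almost everywhere on $W\times I$.
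\end{proof}

\subsection{Measures on the exceptional locus}

\begin{proof}[Proof of Theorem A on $X$]
Let $\mu$ be ergodic on $X$. Put $\nu=c_*\mu$ and write $\mu=\int\mu_z\,d\nu(z)$. We know that $\nu$ is analytic. Let $Y$ be the associated subvariety, and $Z$ a box which is open in $\supp\nu$ and on which $\nu$ has a positive analytic density.

{\bf Step 1: the conditional measures.} The bundle $H'$ embeds $X$ equivariantly in $\PP=\PP(c_*H')$, and $\Gamma$ acts by projective maps between the fibers of $\PP\to N$. Over a dense Zariski open part of $Y$, this is a projective bundle. Shrinking $Z$, we identify $\PP|_Z$ analytically with $Z\times\PP^r$.

The orbits of $PGL(r+1,\C)$ on the space of probability measures on $\PP^r$ are locally closed \cite[\S3.2]{Z}. By ergodicity, almost all $\mu_z$ are projectively equivalent to one measure $m$. The stabilizer $\mathsf S$ of $m$ is ergodic for $m$, since an $\mathsf S$-invariant Borel set gives rise to a $\Gamma$-invariant set.

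Let $\Pi$ be a projective subspace of least dimension with $m(\Pi)>0$. As in Lemma \ref{carrier}, $m$ is carried by finitely many $\mathsf S$-translates of $\Pi$, which meet in null sets. The measure $m|_\Pi$ vanishes on proper subspaces, so its stabilizer in $PGL(\Pi)$ is compact by Furstenberg's lemma \cite[\S3.2]{Z}. This stabilizer is ergodic for $m|_\Pi$. Hence $m|_\Pi$ is the invariant measure on one orbit of a compact Lie group, and $m$ is analytic.

We obtain a measurable map $f:z\mapsto\mu_z$ from $Z$ to the analytic manifold $\mathcal M=PGL(r+1,\C)/\mathsf S$. It suffices to show that $f$ agrees almost everywhere with an analytic map on some open set. Indeed, a local lift of that map to $PGL(r+1,\C)$ identifies $\mu$ analytically with $\nu\times m$.

{\bf Step 2: moments are separately analytic.} Embed $\PP$ in a projective space, and the latter analytically in a Euclidean space. For a real polynomial $\phi$ on this space, put $f_\phi(z)=\int\phi\,d\mu_z$. We show that $f_\phi$ is separately analytic.

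Let $\mu^b$ be the conditional measure of $\mu$ over a typical fiber $\pi_1^{-1}(b)$, and let $X_b$ be the Zariski closure of its support. The variety $X_b$ lies in a fiber of $\pi$. So $p_1$ preserves the numerical class of the ample bundle $H'\otimes c^*H^l$, $l\gg0$, on $X_b$. Hence $p_1|_{X_b}$ lies in an algebraic group of automorphisms. Let $\mathsf G$ be the Zariski closure of the group it generates; $\mathsf G$ is commutative.

If $x\in X_b$ is recurrent for $p_1$, then powers of $p_1$ return arbitrarily close to the identity in the Lie group $\mathsf G/\mathsf G_x\cong\mathsf Gx$. So they form a relatively compact subgroup there. Recurrent points are Zariski dense in $X_b$ by Poincar\'e's theorem, so finitely many of them have trivial common stabilizer. Thus $\langle p_1\rangle$ is relatively compact in $\mathsf G$.

Let $\mathsf K\subset\mathsf G\times\T_1$ be the compact Lie group generated by $(p_1,t_1(b))$. It maps onto $G_1(b)$. By continuity it preserves $\mu^b$ and commutes with the projection $c$. By uniqueness of disintegration and Fubini's theorem, for almost every $z$ over $b$ we have
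\[
f_\phi(az)=\int\phi(hx)\,d\mu_z(x)\quad\text{for almost all }(h,a)\in\mathsf K.
\]
The right side is analytic on $\mathsf K$. This proves the claim for slices of the first kind, and the second kind is treated with $p_2$.

{\bf Step 3: joint analyticity.} We have $f_\phi(z)=\Psi_\phi(z,f(z))$, where $\Psi_\phi(z,m')=\int\phi(z,\cdot)\,dm'$ is analytic on $Z\times\mathcal M$. Near any point, $z$ and finitely many of the functions $\Psi_\phi$ form a coordinate system. Indeed, polynomials are $C^1$-dense on $\{z\}\times\PP^r$. So a projective vector field $\zeta$ with $\int\zeta\phi\,dm'=0$ for all $\phi$ preserves $m'$.

Choose such a coordinate neighbourhood containing $(z,f(z))$ for a set of $z$ of positive measure. Apply Lemma \ref{cross} to the corresponding functions $f_\phi$, at a typical density point of this set. We obtain an analytic map $\hat f$, defined on a small product neighbourhood, which equals $f$ on a set of positive measure. For every polynomial $\phi$, the separately analytic function $f_\phi(z)-\Psi_\phi(z,\hat f(z))$ then vanishes almost everywhere. Moments determine a compactly supported measure, so $f=\hat f$ almost everywhere.
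\end{proof}

\section{Variations of Hodge structures and invariant subbundles}

In this section $X=M$ is a single hyperk\"ahler manifold of dimension $2n$. We take $Y=N$ and $\widetilde Y=M$, and write $A_b$ for the fiber of $\pi_1$ over $b\in B^0$. The bundles $\ft_i$ have a flat connection, a flat rational structure and a complex structure $J$.

\subsection{Flat subbundles}

By \cite[Lemma 5.5 and Corollary 5.6]{AV}, every flat $2$-form on $\ft_i$ is a multiple of the polarization, and the rational monodromy is irreducible unless $\pi$ is isotrivial. The polarization is non-degenerate on $J$-invariant subspaces. So the first fact implies:
\begin{equation}\label{irr}
\text{a flat $J$-invariant subbundle of $\ft_i$ is either $0$ or $\ft_i$.}
\end{equation}

\begin{lemma}\label{nofix}
Let $C$ be an abelian variety. If $\pi$ is not isotrivial, then $\Hom(A_b,C\times\overline{A_b})=0$ for almost all $b$.
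\end{lemma}

\begin{proof}
Otherwise one non-zero integer matrix defines a homomorphism $A_b\to C$, or $A_b\to\overline{A_b}$, for a set of $b$ of positive measure. By analyticity it does so on a ball. In the first case, pulling back a $1$-form gives a non-zero flat section of $H^{1,0}$. In the second case we get a flat endomorphism $R$ of $H^1$ with $R(H^{0,1})=\operatorname{im}R\cap H^{1,0}\neq0$. This subspace varies both antiholomorphically and holomorphically, so it is flat.

By analytic continuation, the flat sections of $H^{1,0}$ form a local system. Its annihilator in $\ft_1$ is zero by \eqref{irr}. So $H^{1,0}$ is flat and $\pi$ is isotrivial.
\end{proof}

\begin{lemma}\label{flat}
Let $K=K_1\oplus K_2\subset TM$, with $K_i\subset\ft_i$, be a measurable $\Gamma$-invariant real subbundle. Suppose that the $K_i$ take countably many values in flat trivializations. Then each $K_i$ is almost everywhere the pullback of a flat subbundle over $B^0$. Moreover, $dt_1(K_2)=K_1$ and $dt_2(K_1)=K_2$.
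\end{lemma}

\begin{proof}
Since $K_i$ is $p_i$-invariant, it depends only on $\pi_i(x)$. For $v\in T_xM$, in flat coordinates, $\frac1mDp_1^m(v)$ tends to $dt_1(v)\in\ft_1$. Poincar\'e recurrence on sets where $K$ is continuous gives $dt_1(K_2)\subset K_1$. The map $dt_1:\ft_2\to\ft_1$ is invertible almost everywhere. By symmetry, both inclusions are equalities.

Let $A$ be a typical fiber of $\pi_2$. The map $\pi_1:A\to B$ is finite and surjective, since a nef and big bundle on $A$ is ample. On the connected manifold $A^*=A\cap\pi_1^{-1}(B^0)$, the space $K_2$ is a fixed space of translation-invariant vector fields. On a subset of positive measure in a small ball, $dt_1(K_2)$ equals a fixed flat subspace $K_0$. By analytic continuation, $dt_1(K_2)\subset K_0$ on the whole universal cover of $A^*$, with equality almost everywhere. So $K_1$ is flat over $A^*$, hence over $B^0$. The same argument applies to $K_2$.
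\end{proof}

\subsection{Isotrivial fibrations}

Suppose that $\pi$ is isotrivial, with fiber $A$. Then $J$ is flat and the monodromy is finite. The maps $t_i$ are holomorphic, and become rational maps to $A$ on a finite cover. The pair $(t_1,t_2)$ gives local holomorphic coordinates on a dense Zariski open subset of $M$.

\begin{lemma}\label{kummer}
Suppose that $TM$ carries a $\Gamma$-invariant field $R$ of invertible antilinear endomorphisms. If $R$ is locally constant in the coordinates $(t_1,t_2)$ on an open set of full measure, then $(M,\Gamma)$ is of Kummer type.
\end{lemma}

\begin{proof}
On a small open set, the Jacobian matrix $D$ of $\gamma\in\Gamma$ satisfies $DR'=R''D$, with $R'$ and $R''$ constant, invertible and antilinear. So $D$ is both holomorphic and antiholomorphic, hence constant. Thus $\Gamma$ preserves the rational flat connection for which $dt_1$ and $dt_2$ are parallel.

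Let $\widehat N\to N$ be the normal finite Galois cover defined by the holonomy of this connection. All elements of $\Gamma$ lift to it. The branch locus is therefore invariant, and by Theorem \ref{subvar} it has no component of dimension $2n-1$. So $\widehat N$ has a nowhere vanishing holomorphic volume form outside codimension $2$, and its Kodaira dimension is at most $0$. On the other hand, $(t_1,t_2)$ is a generically finite rational map from $\widehat N$ to $A\times A$. The Kodaira dimension is thus $0$.

By Kawamata's theorem \cite{K}, the Albanese map of a smooth model of $\widehat N$ is surjective with connected fibers. Being generically finite, it is birational. Birational self-maps of an abelian variety are affine, which finishes the proof.
\end{proof}

\section{Measurable rigidity}

We apply Proposition \ref{meas} with $\widetilde Y=M\times M'$. The data of Theorem \ref{subvar} can be taken to be the products of the data for the two factors, with a common $\gamma$. Then $Y^\circ$ is a product of dense Zariski open sets. It has full measure for every {\bf joining}, that is, every invariant measure whose marginals are the two volumes. An ergodic joining is therefore locally a density on a box. The tangent space of this box is $W_1\oplus W_2$, where $W_i\subset\ft_i\oplus\ft_i'$ is a rational subspace.

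\subsection{Factors}

\begin{proof}[Proof of Theorem C (ii)]
Let $\sigma$ be a factor map, with conditional measures $\mu_w$. Consider the joining $\lambda=\int\mu_w\times\mu_w\,dw$ on $M\times M$. By Theorem A, it is a countable combination of ergodic joinings. Disintegrating over the first coordinate $x'$, we see that $\mu_{\sigma(x')}$ is a countable sum of densities on submanifolds. Its tangent space at a typical point $x$ is
\[
K(x)=K_1\oplus K_2,\qquad K_i=W_i\cap(0\oplus\ft_i).
\]
Such a measure determines its tangent spaces almost everywhere. So $K(x)$ does not depend on $x'$, and it defines an invariant subbundle. By Lemma \ref{flat}, the $K_i$ are flat, rational and of equal rank.

Suppose that $0\ne K\ne TM$. Then $\pi$ is isotrivial. Applying \eqref{irr} to $K_i\cap JK_i$ and $K_i+JK_i$, we get $TM=K\oplus JK$. In the coordinates $(t_1,t_2)$, the bundle $K$ is constant by Lemma \ref{flat}. Complex conjugation with respect to $K$ then satisfies Lemma \ref{kummer}, contrary to our assumption.

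If $K=TM$, then $\mu_w\ll\vol$, so the factor is atomic, hence finite. It is trivial by Corollary \ref{erg} (i). If $K=0$, the $\mu_w$ are atomic. The invariant function $x\mapsto\mu_{\sigma(x)}(\{x\})$ is then a positive constant, so the fibers are finite.
\end{proof}

\subsection{Equivariant maps}

\begin{lemma}\label{ax}
Let $f:(\mathcal A,0)\to(\widetilde{\mathcal A},0)$ be a biholomorphic germ between abelian varieties whose graph is open in an algebraic subvariety. Suppose that $f$ maps the germ of $\exp E$ onto the germ of $\exp\widetilde E$, where $E$ and $\widetilde E$ are complex subspaces of the Lie algebras. Let $C$ be the Zariski closure of $\exp E$. If $C_0\subset C$ is an abelian subvariety with $\Hom(C_0,\widetilde{\mathcal A})=0$, then $\Lie C_0\subset E$.
\end{lemma}

\begin{proof}
Let $\widetilde C$ be the Zariski closure of $\exp\widetilde E$. Let $R$ be a resolution of the Zariski closure of the graph of $f|_{\exp E}$. It is generically finite over both $C$ and $\widetilde C$. An open piece of the graph gives a connected Zariski dense complex submanifold $\Lambda\subset R$ along which both projections are \'etale.

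Take a basis $\eta_a$ of the holomorphic $1$-forms on $C$ vanishing on $E$, and a similar basis $\tilde\eta_b$ on $\widetilde C$. Each gives a frame of the conormal bundle of $\Lambda$. By Zariski density, $\eta_a=\sum_b f_{ab}\tilde\eta_b$ on $R$, with rational functions $f_{ab}$. Differentiating gives $\sum_b df_{ab}\wedge\tilde\eta_b=0$. Contracting with vectors tangent to $\Lambda$ shows that the $f_{ab}$ are constant on $\Lambda$, hence on $R$.

So the $\eta_a$ lie in the complexification of the Hodge structure $H^1(C,\Q)\cap H^1(\widetilde C,\Q)\subset H^1(R,\Q)$. Its restriction to $C_0$ vanishes, because $\Hom(C_0,\widetilde C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem C (i)]
{\bf Step 1: $\Phi$ is analytic.} The graph of $\Phi$ carries an ergodic joining $\lambda$. The projection of one of its boxes to $M$ is generically submersive, and is injective on a set of full measure. So $\Phi$ is analytic on an open set of full measure, after a change on a null set, and its graph is locally a box. We have $D\Phi=D_1\oplus D_2$, where $D_i:\ft_i\to\ft'_i$ is a surjective rational linear map with graph $W_i$.

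Write $D^+$ and $D^-$ for the complex linear and antilinear parts of a real linear map $D$. The bundles
\[
K^\pm=\ker(D\Phi)^\pm=\ker D_1^\pm\oplus\ker D_2^\pm
\]
are $\Gamma$-invariant and $J$-invariant. We will show that one of them is $TM$.

Fix a box $S_1\times S_2$ and a point $\tilde b\in S_1$. For $b\in S_1$, let $A\times A'$ be the fiber of $M\times M'$ over $b$, and put
\[
\mathcal A=A\times A'\times\overline{A}\times\overline{A'}.
\]
Define $\widetilde{\mathcal A}$ in the same way over $\tilde b$. The algebraic germ $(b,b_2)\mapsto(\tilde b,b_2)$ between the two fibers maps slice to slice. So its product with its complex conjugate satisfies Lemma \ref{ax}, with $E$ the complex span of $\{(w,w):w\in W_1\}$. The space $E$ projects isomorphically onto $\Lie(A\times\overline A)$, and surjects onto $\Lie A'$. Its elements with zero third component are exactly
\begin{equation}\label{E}
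(v,\ D_1^+v,\ 0,\ D_1^-v),\qquad v\in\Lie A.
\end{equation}
Let $C$ be the Zariski closure of $\exp E$.

{\bf Step 2: the non-isotrivial case.} Suppose that the fibration of $M$ is not isotrivial. By Lemma \ref{nofix}, $\Hom(A,\widetilde{\mathcal A}\times\overline A)=0$ for almost all $b$. Let $C_0\subset C$ be the largest abelian subvariety all of whose simple isogeny factors occur in $A$. It maps onto $A$ and trivially to $\overline A$. By Lemma \ref{ax}, its Lie algebra lies in $E$, so it is the space \eqref{E}.

Hence $D_1^\pm$ are rational maps, and likewise $D_2^\pm$. By Lemma \ref{flat} and \eqref{irr}, each of $K^\pm$ is $0$ or $TM$. If both were zero, $A'$ would contain subvarieties isogenous to $A$ and to $\overline A$. These have no common factor, so $\dim A'\ge2\dim A$. This contradicts the surjectivity of $D_1$.

{\bf Step 3: the isotrivial case.} Suppose that the fibration of $M$ is isotrivial. Then so is that of $M'$. Otherwise $\Hom(A',\widetilde{\mathcal A})=0$ for almost all $b$. The largest abelian subvariety of $C$ whose simple factors occur in $A'$ would then be non-zero, have Lie algebra in $E$, and map trivially to $A\times\overline A$. This is impossible.

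Both complex structures are now flat, so $\ker D_i^\pm$ take countably many values. Again each of $K^\pm$ is $0$ or $TM$. Suppose that both are zero. Since $\dim M'\le\dim M$, the maps $(D\Phi)^\pm$ are invertible. On a box, $(t_i,t'_i\circ\Phi)$ lies in a coset of the torus with Lie algebra $W_i$. So $\Phi$ is real affine in the coordinates $(t_1,t_2)$ and $(t'_1,t'_2)$. The field $((D\Phi)^+)^{-1}(D\Phi)^-$ then satisfies Lemma \ref{kummer}, contrary to our assumption.

{\bf Step 4: $\Phi$ is rational.} Replacing $M'$ by its conjugate if necessary, we have $K^-=TM$ and $K^+=0$. So $\Phi$ is locally biholomorphic almost everywhere, and the $W_i$ are Lie algebras of abelian subvarieties. The slices of a box are therefore open in algebraic varieties. The same follows for $S_1$, for $S_2$, and for the box itself.

By Lemma \ref{carrier}, $\lambda$ is carried by an invariant subvariety $Y\subset M\times M'$ with $\dim Y=\dim M$. We can take $Y$ irreducible, since finite index subgroups are ergodic on $M$. The graph of $\Phi$ is an invariant subset of positive Lebesgue measure in $Y$. By Corollary \ref{erg} (i), applied to the birational image of $Y$ under the contraction, it has full measure. Thus $Y\to M$ has degree one, and $Y$ is the graph of a generically finite rational map equal to $\Phi$ almost everywhere. If $\Phi$ is a measurable isomorphism, this map has degree one.
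\end{proof}

\end{document}
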